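\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\g}{\mathfrak g}
\newcommand{\sJ}{\mathsf J}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\sz}{\hat\sigma^{\mathsf z}}
\newcommand{\Sx}{\hat\Sigma^{\mathsf x}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\nc}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Spectral gap off criticality]{Spectral Gap and Exponential Decay for the Transverse Field Ising Model off Criticality}
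\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Crawford and Ioffe proved that truncated correlations of the transverse field Ising model decay exponentially in a positive longitudinal field, at a rate which depends on that field. We show that at every non-critical point the rate can be chosen independently of the field, and that it is at least a power of the distance to the critical curve. In particular the ground state is gapped throughout the ordered phase, in every dimension and for every finite range ferromagnetic interaction. On the torus, exactly two levels lie below the gap. The proofs rest on a correlation inequality for finite Ising ferromagnets, which bounds truncated correlations in terms of the magnetization and of minimal cuts.
\end{abstract}
\maketitle

\section{The model and the results}

Let $\T_N$ be the $d$-dimensional discrete torus of side $N$. Let $J_{ij}=J_{i-j}=J_{j-i}\ge0$ be an interaction of finite range $R<N/2$ whose support generates $\Z^d$. We use the normalization of Crawford and Ioffe \cite{CI},
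\begin{equation}\label{ham}
-\cH_N=\frac\rho2\sum_{i,j}J_{ij}\sz_i\sz_j+h\sum_i\sz_i+\lambda\sum_i\Sx_i ,
\end{equation}
where $\Sx=(I+\hat\sigma^{\mathsf x})/2$, and $\hat\sigma^{\mathsf x},\sz$ are Pauli matrices. For space-time points $\su=(i,s)$ and $\sv=(j,t)$ with $0\le s-t\le\beta$, put
\[
\la A_\su B_\sv\ra=\frac{\operatorname{Tr}\big(e^{-(\beta-s+t)\cH_N}A_i\,e^{-(s-t)\cH_N}B_j\big)}{\operatorname{Tr}e^{-\beta\cH_N}},
\qquad \la A;B\ra=\la AB\ra-\la A\ra\la B\ra .
\]
The ground state $\beta=\infty$ is the limit $\beta\to\infty$ at fixed $N$. We write $\dd(\su,\sv)=|i-j|+|s-t|$, with distances taken on the torus and on the time circle.

Fix $K\ge1$. We assume throughout that
\[
K^{-1}\le\rho,\lambda\le K,\qquad K^{-1}\le\beta\le\infty,\qquad\text{and}\qquad \beta=\infty\ \text{ if } d=1 .
\]
Positive constants $c,C,c_1,\dots$ depend only on $d$, $J$ and $K$.

The spontaneous magnetization is $M^*(\beta,\rho,\lambda)=\lim_{h\downarrow0}\lim_{N\to\infty}\la\sz_0\ra$. It is non-decreasing in $\rho$ and non-increasing in $\lambda$. Set
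\[
\tau=\sup\{t:\ M^*(\beta,e^{-t}\rho,e^{t}\lambda)>0\},\qquad \Delta=\min\{1,|\tau|\}.
\]
The \emph{ordered phase} is $\{\tau>0\}$ and the \emph{disordered phase} is $\{\tau<0\}$. Their common boundary in the $(\rho,\lambda)$-quadrant is the critical curve $\{\tau=0\}$, and $\Delta$ measures the distance to it. For $\beta=\infty$ the curve is a ray $\lambda=\lambda_c\rho$, and $\tau=\frac12\log(\lambda_c\rho/\lambda)$. Finally, let
\[
h_*=N^{-d}\ \text{ if }\beta=\infty,\qquad h_*=N^{-1}\ \text{ if }\beta<\infty .
\]

\begin{bigthm}\label{A}
There exist $\nu=\nu(d)$ and $c_1,c_2$ such that, if $\Delta>0$ and $h_*\le h\le1$, then with $\mu=c_1\Delta^\nu$,
\begin{equation}\label{decay}
0\le\la\sz_\su;\sz_\sv\ra\le c_2e^{-\mu\dd(\su,\sv)},\qquad
|\la\Sx_\su;\Sx_\sv\ra|+|\la\sz_\su;\Sx_\sv\ra|\le c_2e^{-\mu\dd(\su,\sv)} .
\end{equation}
In the ordered phase one can take $\mu=c_1\Delta^4$ as soon as $N\ge c_2\Delta^{-\nu}$.
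\end{bigthm}

The constants do not depend on $h$, so the bounds persist in the plus state at $h=0$, obtained by letting $N\to\infty$ and then $h\downarrow0$. For a finite $\Lambda\subset\Z^d$, let $\cH_\Lambda^+$ be the Hamiltonian \eqref{ham} on $\Lambda$ with $\sz_j$ replaced by $+1$ outside $\Lambda$.

\begin{bigthm}\label{B}
Let $\beta=\infty$ and $\lambda\ne\lambda_c\rho$. Put $\mu=c_1\Delta^4$ in the ordered phase and $\mu=c_1\Delta^\nu$ in the disordered phase.
\begin{enumerate}
\item For every finite $\Lambda$ and every $h\ge0$, the spectral gap of $\cH^+_\Lambda$ is at least $\mu$.
\item Let $E_0\le E_1\le\dots$ be the eigenvalues of $\cH_N$ at $h=0$. In the disordered phase, $\liminf_N(E_1-E_0)\ge\mu$. In the ordered phase,
\[
\lim_{N\to\infty}(E_1-E_0)=0\qquad\text{and}\qquad\liminf_{N\to\infty}(E_2-E_0)\ge\mu .
\]
\end{enumerate}
\end{bigthm}

Both theorems are derived from a classical inequality. Let $G$ be a finite graph with vertex set $V\cup\{\g\}$ and couplings $\sJ_e>0$. The spin at the ghost site $\g$ is $+1$, so that the couplings to $\g$ are external fields. Give each edge the capacity $p_e=1-e^{-2\sJ_e}$. For $S\subset V$, let $\partial S$ be the set of edges with exactly one endpoint in $S$, and put
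\[
\Phi(S)=\min_{S\subset U\subset V}\ \sum_{e\in\partial U}p_e,\qquad
\Phi(x,y)=\inf\{\Phi(S):\ S\subset V\text{ connected},\ x,y\in S\}.
\]
Define weakened couplings $\sJ_e(t)$ by $e^{2\sJ_e(t)}-1=e^{-t}(e^{2\sJ_e}-1)$.

\begin{bigthm}\label{C}
Let $0<\delta\le1$. Suppose that, with the couplings $\sJ(\delta)$, every vertex has magnetization at least $m>0$. Then, with the couplings $\sJ$,
\[
\la\sigma_x;\sigma_y\ra\le\exp\big(-10^{-5}\,\delta^2m^4\,\Phi(x,y)\big)\qquad\text{for all }x,y\in V.
\]
\end{bigthm}

For example, take the classical finite range Ising model on $\Z^d$, $d\ge2$, with $\beta_c<\beta\le2\beta_c$. In a box with plus boundary conditions, disjoint rays to the boundary give $\Phi(x,y)\ge c|x-y|$. Together with the mean-field lower bound on the magnetization \cite{ABF}, Theorem~\ref{C} yields $\la\sigma_x;\sigma_y\ra^+\le\exp(-c(\beta-\beta_c)^4|x-y|)$.

Let us indicate the limits of these results. At $\beta=\infty$ the threshold $h_*$ has the correct order, since by Theorem~\ref{B} the gap in the ordered phase closes when $hN^d\to0$. The critical curve cannot be included in general. Indeed, for the nearest neighbour ground state in $d\ge2$, the critical magnetization tends to zero with $h$ \cite{Bj} but is at least $ch^{1/3}$ \cite{BG}, so the susceptibility is unbounded. We do not claim that the exponents $4$ and $\nu$ are optimal. For the nearest neighbour chain the gap is linear in $\Delta$ \cite{Pf}, and we do not prove a linear bound in general.

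Section~\ref{S2} recalls the representations and inequalities that we use. Theorem~\ref{C} is proved in Section~\ref{S3}. Section~\ref{S4} transfers it to the quantum model and derives estimates on the magnetization. Theorems~\ref{A} and \ref{B} are proved in Sections~\ref{S5} and \ref{S6}.

\smallskip
{\bf A Bibliographical Remark.}

(a) Theorem~A of \cite{CI} gives exponential decay for $h>0$, with constants that depend on $h$. Rayudu and Takahashi \cite{RT} and Bravyi, Gosset, Liu and Wong \cite{BGLW} recently deduced from the Lee--Yang property a gap proportional to $h$, for large classes of Hamiltonians. Such bounds vanish with $h$. At $h=0$, exponential decay in the disordered phase follows from the sharpness results of \cite{BG,CI}; there our contribution is the polynomial rate. In the ordered phase we know of a proof of the gap only for exactly solved chains \cite{Pf} and in perturbative regimes.

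(b) For the classical model, exponential decay at all $\beta>\beta_c$ is due to Duminil-Copin, Goswami and Raoufi \cite{DGR}. Other proofs were given by Gunaratnam, Panagiotis, Panis and Severo \cite{GPPS} and by Ge, Li, Mei and Xia \cite{GLMX}. These proofs rely on slab percolation \cite{Bo} or on coarse graining, and state no explicit rate. We need neither tool.

(c) Several steps adapt known ideas. Lemma~\ref{cut} is a version of the Lebowitz--Pfister argument for positivity of the surface tension \cite{LP}; see also \cite{Se}. The sprinkling in Lemma~\ref{finite} follows Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}, who treat Bernoulli percolation and build on an argument of Hutchcroft. The idea that a set missed by the ghost cluster carries no information about the phase, which underlies Lemma~\ref{currents}, is also used in \cite{GLMX}. Lemma~\ref{low} adapts an argument of Lebowitz \cite{Le}, and the trial state for $E_1$ is of the type studied in \cite{KT}.

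\section{Stochastic geometry of finite ferromagnets}\label{S2}

Let $G$ be as in Theorem~\ref{C}. We write $\sigma_A=\prod_{x\in A}\sigma_x$ and $w_e=e^{2\sJ_e}-1$. A subscript $t$ refers to the couplings $\sJ(t)$, and $G\setminus S$ is the graph with the vertices of $S$ deleted. Note that
\begin{equation}\label{flow}
-\frac{\dd}{\dd t}\sJ_e(t)=\frac12\,\frac{e^{-t}w_e}{1+e^{-t}w_e}\ge\frac{p_e}6\qquad(0\le t\le1).
\end{equation}

\subsubsection{Correlation inequalities}
By the Griffiths inequalities, $\la\sigma_A\ra$ is non-negative and non-decreasing in the couplings, and $\la\sigma_A;\sigma_B\ra\ge0$. By the GHS inequality \cite{GHS}, $\la\sigma_x;\sigma_y\ra$ is non-increasing in the non-negative fields. We need four further inequalities.

\emph{Ginibre} \cite{Gi,Le}. Let $\la\cdot\ra$ and $\la\cdot\ra'$ have couplings, possibly multi-spin, with $|\sJ'_D|\le\sJ_D$ for all sets $D$. Then $|\la\sigma_A\ra'|\le\la\sigma_A\ra$ and
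\begin{equation}\label{gin}
\la\sigma_A\sigma_B\ra-\la\sigma_A\sigma_B\ra'\ge\big|\la\sigma_A\ra\la\sigma_B\ra'-\la\sigma_B\ra\la\sigma_A\ra'\big| .
\end{equation}

\emph{Ding--Song--Sun} \cite[Theorem 1.1]{DSS}. For ferromagnetic pair couplings, a field $k\ge0$ and an arbitrary field $b$,
\begin{equation}\label{dss}
\la\sigma_y\ra_{k+b}+\la\sigma_y\ra_{k-b}=\la\sigma_y\ra_{b+k}-\la\sigma_y\ra_{b-k}\le2\la\sigma_y\ra_k .
\end{equation}

\emph{Newman} \cite{Ne}. Let $\operatorname{osc}_xf$ be the largest change of $f$ under a flip of $\sigma_x$. The FKG inequality implies
\begin{equation}\label{new}
|\la f;f'\ra|\le\sum_{x,y}\operatorname{osc}_xf\ \operatorname{osc}_yf'\ \la\sigma_x;\sigma_y\ra .
\end{equation}

\emph{Simon--Lieb}, in the form of \cite[Lemma 2.7]{DT}. At zero field, for $o\in S$ and $z\notin S$,
\begin{equation}\label{sl}
\la\sigma_o\sigma_z\ra\le\varphi(S)\max_{y\notin S,\ y\sim S}\la\sigma_y\sigma_z\ra,\qquad
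\varphi(S)=\sum_{x\in S,\,y\notin S}\tanh(\sJ_{xy})\la\sigma_o\sigma_x\ra_S ,
\end{equation}
where $\la\cdot\ra_S$ is the free measure on $S$.

\subsubsection{Random clusters}
The measure $\phi_t$ gives a set $\omega$ of open edges the weight $2^{k(\omega)}\prod_{e\in\omega}e^{-t}w_e$, where $k(\omega)$ counts the clusters in $V\cup\{\g\}$. It is stochastically decreasing in $t$, and we write $\phi=\phi_0$. Giving the spin $+1$ to the cluster $\cC_\g$ of the ghost, and independent fair signs to the other clusters, produces $\la\cdot\ra_t$. For these facts, and for Holley's criterion, see \cite{Gr}.

\subsubsection{Random currents}
A current $n$ assigns a non-negative integer to each edge and has weight $\prod_e\sJ_e^{n_e}/n_e!$. Its sources $\partial n$ are the vertices of $V$ of odd degree. Let $Z^A_H$ be the total weight of currents on a subgraph $H$ with sources $A$. Put $Z_H=Z_H^\emptyset$ and $Z=Z_G$, so that $\la\sigma_A\ra=Z^A_G/Z$. The switching lemma \cite{GHS,Ai} states the following. If $n_1+n_2$ is given and connects $z$ to $\g$, then its splittings with sources $(A,B)$ and those with sources $(A\triangle\{z\},B\triangle\{z\})$ have the same total weight. Consequently $Z^2\la\sigma_x;\sigma_y\ra$ is the total weight of the pairs with
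\begin{equation}\label{switch}
\partial n_1=\{x\}\triangle\{y\},\qquad\partial n_2=\emptyset,\qquad x\nc\g\ \text{ in }n_1+n_2 .
\end{equation}

\section{Minimal cuts and the proof of Theorem C}\label{S3}

Fix $G,\delta,m$ as in Theorem~\ref{C}, and set $\kappa=\delta^2m^2/4000$. We first show that random clusters which avoid the ghost have small cuts. This gives a large deviation bound for spins. Random currents then turn that bound into decay of correlations.

\subsubsection{Magnetization next to a deleted set}

\begin{lemma}\label{cut}
Put arbitrary non-negative couplings on the edges of $G$, keeping the capacities $p_e$. Let $S\subset V$ and let $b\ge0$ be a field. Let $\la\cdot\ra^\pm$ be the measure with the additional field $\pm b$, conditioned on $\sigma\equiv\pm1$ on $S$. Suppose that $\la\sigma_x\ra^+\ge m_0>0$ for all $x$, and put $r_x=\la\sigma_x\ra^-/\la\sigma_x\ra^+$. Then
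\[
\sum_ep_e\big(\la\sigma_e\ra^+-\la\sigma_e\ra^-\big)\ge m_0^2\int_{-1}^1\Phi(\{r<\theta\})\,\dd\theta ,
\]
and every term on the left is non-negative.
\end{lemma}

\begin{proof}
By the Ginibre inequality, $|r|\le1$ and $\la\sigma_x\sigma_y\ra^+-\la\sigma_x\sigma_y\ra^-\ge m_0^2|r_x-r_y|$. When $x$ or $y$ lies in $S\cup\{\g\}$ this is immediate, since $r=-1$ on $S$ and $r_\g=1$. Finally, $\sum_{e=xy}p_e|r_x-r_y|=\int_{-1}^1\sum_{e\in\partial\{r<\theta\}}p_e\,\dd\theta$.
\end{proof}

For $e\in\partial S$, let $y(e)$ be the endpoint of $e$ outside $S$.

\begin{lemma}\label{touch}
For every $S\subset V$,
\[
\sum_{e\in\partial S}p_e\la\sigma_{y(e)}\ra_{G\setminus S,\,\delta/2}\ge\frac{\delta m^2}{192}\,\Phi(S).
\]
\end{lemma}

\begin{proof}
For $0\le t\le\delta$, use the coupling $e^{-t}p_e$ on each $e\in\partial S$ and the coupling $\sJ_e(t)$ on the other edges. Let $\la\cdot\ra^\pm$ be the corresponding measures conditioned on $\sigma\equiv\pm1$ on $S$. Let $F(t)$ be the logarithm of the ratio of their partition functions. Thus
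\[
F(t)=\log\frac{\la e^{Y_t}\ra_{G\setminus S,t}}{\la e^{-Y_t}\ra_{G\setminus S,t}}\ge0,\qquad Y_t=e^{-t}\sum_{e\in\partial S}p_e\sigma_{y(e)} .
\]

We claim that $\la\sigma_x\ra^+\ge m/4$. Add the field $\sJ_e(\delta)$ at $y(e)$ for each $e\in\partial S$ in turn. By Griffiths, the final magnetization at $x$ is at least $m$. Adding a field $k$ at $y$ raises $\la\sigma_x\ra$ by
\[
\frac{\la\sigma_x;\sigma_y\ra\tanh k}{1+\la\sigma_y\ra\tanh k}\le\la\sigma_x;\sigma_y\ra\tanh k .
\]
Moreover $\tanh\sJ_e(\delta)\le p_e$, and by GHS the truncated correlations only decrease along the way. Hence
\[
m\le\la\sigma_x\ra^++e^t\la\sigma_x;Y_t\ra^+\le(1+e^t)\la\sigma_x\ra^+ .
\]
The last step holds because $\la\sigma_x\ra^+$ is concave and non-negative as a function of a factor $s\in[0,1]$ multiplying $Y_t$. This proves the claim.

By \eqref{flow}, every coupling decreases at speed at least $p_e/6$. Apply Lemma~\ref{cut} with $b=0$. Since $\{r<\theta\}\supset S$ for $\theta>-1$, we obtain $-F'(t)\ge m^2\Phi(S)/48$. Therefore $F(\delta/2)\ge\delta m^2\Phi(S)/96$.

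On the other hand, replace $Y_t$ by $sY_t$ in the formula for $F(t)$. By \eqref{dss}, the derivative in $s$ is at most $2\la Y_t\ra_{G\setminus S,t}$. So $F(t)\le2\la Y_t\ra_{G\setminus S,t}$, and we take $t=\delta/2$.
\end{proof}

\subsubsection{Clusters which avoid the ghost}
Let $\cC_B$ be the union of the open clusters which meet $B$.

\begin{lemma}\label{finite}
For every $B\subset V$, we have $\phi\big[\one_{\{B\nc\g\}}\,e^{\kappa\Phi(\cC_B)}\big]\le1$.
\end{lemma}

\begin{proof}
Let $\eta=\delta/5$. Split the open edges into two kinds: an edge is closed, \emph{weak} or \emph{strong}, with respective weights $1$, $\eta p_e$ and $w_e-\eta p_e$. The factor $2^{k(\omega)}$ is kept, where $\omega$ consists of the weak and the strong edges. Then $\omega$ has law $\phi$.

Let $\cK$ be the cluster of $\g$ in the graph of strong edges. On $\{B\nc\g\}$, let $D$ be the set of edges between $\cC_B$ and $\cK$. All of them are closed. Making the edges of a subset $D'\subset D$ weak multiplies the weight by at least $\prod_{e\in D'}\eta p_e/2$.

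The original configuration and $D'$ can be recovered from the result. Indeed, $\cK$ has not changed, and the original $\cC_B$ is the set reached from $B$ along open edges with no endpoint in $\cK$. These two sets determine $D$. Summing over $D'$, we get
\begin{equation}\label{inj}
\mathbb E\Big[\one_{\{B\nc\g\}}\prod_{e\in D}\big(1+\tfrac12\eta p_e\big)\Big]\le1 .
\end{equation}

Condition on $\cC_B=S\not\ni\g$. The edges of $G\setminus S$ then follow the same three-state model on $G\setminus S$. Given all the other edges, the odds that $e$ is strong are
\[
\frac{w_e-\eta p_e}{1+\eta p_e}\ge\frac{1-\eta}{1+\eta}\,w_e\ge e^{-\delta/2}w_e
\]
if its endpoints are joined by other open edges. Otherwise they are at least half of this. Endpoints joined by strong edges are joined by open edges. So by Holley's criterion the strong edges dominate $\phi_{G\setminus S,\delta/2}$, and $y\in\cK$ with conditional probability at least $\la\sigma_y\ra_{G\setminus S,\delta/2}$.

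Now $\log(1+\eta p_e/2)\ge\delta p_e/20$. By Jensen's inequality and Lemma~\ref{touch}, the conditional mean of the product in \eqref{inj} is at least
\[
\exp\Big(\frac\delta{20}\sum_{e\in\partial S}p_e\la\sigma_{y(e)}\ra_{G\setminus S,\delta/2}\Big)\ge e^{\kappa\Phi(S)} .\qedhere
\]
\end{proof}

\subsubsection{A large deviation bound}
For weights $a_y\ge0$ on $V$, write $a(U)=\sum_{y\in U\cap V}a_y$ and $|a|=a(V)$.

\begin{lemma}\label{ld}
Suppose that $a(U)\le\Phi(U)$ for all $U\subset V$, and let $X=\sum_ya_y\sigma_y$. Then for $s=\kappa m/4$,
\[
\la e^{-sX}\ra\le\exp\big(-\tfrac3{16}\kappa m^2|a|\big).
\]
\end{lemma}

\begin{proof}
Average over the signs of the clusters and apply the Cauchy--Schwarz inequality:
\begin{equation}\label{cs}
\la e^{-sX}\ra^2\le\phi\big[e^{-2sa(\cC_\g)}\big]\ \phi\Big[\prod_{\cC\ne\cC_\g}\cosh^2(sa(\cC))\Big].
\end{equation}

Consider the second factor. Since $2s\le\kappa/2$, for $z\ge0$ we have $\sinh^2(sz)\le s^2z^2e^{2sz}\le(s^2/\kappa)ze^{\kappa z}$. Hence
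\[
\cosh^2(sa(\cC))\le1+\sum_{y\in\cC}\frac{s^2a_y}\kappa\,e^{\kappa a(\cC)} .
\]
Expand the product over clusters, and let $B$ be the set of selected vertices $y$. Using $a(\cC_B)\le\Phi(\cC_B)$ and Lemma~\ref{finite}, we bound the second factor by
\begin{equation}\label{second}
\sum_{B\subset V}\ \prod_{y\in B}\frac{s^2a_y}\kappa\ \phi\big[\one_{\{B\nc\g\}}e^{\kappa a(\cC_B)}\big]\le\exp(s^2|a|/\kappa).
\end{equation}

For the first factor, let $0\le t\le\delta$ and $q\ge0$, and put
\[
F_t(q)=\log\frac{\la e^{qX}\ra_t}{\la e^{-qX}\ra_t}\in[0,2q|a|].
\]
Apply Lemma~\ref{cut} with the couplings $\sJ(t)$, $S=\emptyset$, $b=qa$ and $m_0=m$. Write $I(t,q)=\sum_ya_y(1-r_y)$. By \eqref{flow} and the hypothesis on $a$,
\[
-\partial_tF_t(q)\ge\frac{m^2}6\int_{-1}^1a(\{r<\theta\})\,\dd\theta=\frac{m^2}6I(t,q).
\]
Thus $\int_0^\delta I(t,q)\,\dd t\le12q|a|/m^2$. Also $\la\sigma_y\ra^-=\la\sigma_y\ra^+r_y\ge m-(1-r_y)$, so that
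\[
\partial_q\log\la e^{-qX}\ra_t=-\la X\ra^-\le-m|a|+I(t,q).
\]
For every $t\ge0$ we have $\phi[e^{-2sa(\cC_\g)}]\le\phi_t[e^{-2sa(\cC_\g)}]\le\la e^{-2sX}\ra_t$. Integrating over $q\in[0,2s]$ and averaging over $t\in[0,\delta]$ therefore gives
\[
\log\phi\big[e^{-2sa(\cC_\g)}\big]\le-2sm|a|+\frac{24s^2|a|}{\delta m^2}\le-2sm|a|+\frac{s^2|a|}\kappa .
\]
With \eqref{cs} and \eqref{second}, this yields $\log\la e^{-sX}\ra\le-sm|a|+s^2|a|/\kappa$, which is the claim.
\end{proof}

\subsubsection{From spins to currents}
Let $\pi_S$ be the law of the spins in $S$, and put
\[
\mathcal B(S)=\sum_{\zeta\in\{\pm1\}^S}\sqrt{\pi_S(\zeta)\pi_S(-\zeta)} .
\]

\begin{lemma}\label{currents}
We have $\la\sigma_x;\sigma_y\ra\le\max\mathcal B(S)$, where the maximum is over connected $S\subset V$ containing $x$ and $y$, and is zero if there is no such set.
\end{lemma}

\begin{proof}
Let $\mathbf P$ be the law of two independent sourceless currents on $G$, and let $\cC$ be the cluster of $\g$ in their sum. For $U\ni\g$, let $\alpha(U)$ be the weight of the pairs of sourceless currents on $U$ whose sum connects $U$. Then $\mathbf P(\cC=U)=\alpha(U)Z_{G\setminus U}^2/Z^2$.

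Decompose \eqref{switch} according to the cluster $S$ of $x$ in $n_1$ and the cluster $U$ of $\g$ in $n_1+n_2$. Let $\alpha'(S)$ be the weight of the currents on $S$ which have sources $\{x\}\triangle\{y\}$ and connect $S$. We obtain
\[
\la\sigma_x;\sigma_y\ra=\sum_{S\not\ni\g}\frac{\alpha'(S)Z_{G\setminus S}}Z\sum_{U\ni\g:\ U\cap S=\emptyset}\alpha(U)\,\frac{Z_{G\setminus(S\cup U)}}{Z_{G\setminus S}}\,\frac{Z_{G\setminus U}}{Z}.
\]
The outer weights sum to at most $\la\sigma_x\sigma_y\ra\le1$. We also have $\sum_U\alpha(U)Z^2_{G\setminus(S\cup U)}=Z^2_{G\setminus S}$. By Cauchy--Schwarz, the inner sum is therefore at most $\mathbf P(S\nc\g)^{1/2}$.

It remains to show that $\mathbf P(S\nc\g)^{1/2}\le\mathcal B(S)$. Expanding indicator functions,
\[
\pi_S(\zeta)\pi_S(-\zeta)=4^{-|S|}\sum_{A,B\subset S}(-1)^{|B|}\zeta_A\zeta_B\,\frac{Z_G^AZ_G^B}{Z^2}.
\]
Consider the pairs of currents whose sum connects $S$ to $\g$, and let $z$ be the first vertex of $S$, in a fixed order, so connected. Replacing $(A,B)$ by $(A\triangle\{z\},B\triangle\{z\})$ preserves $\zeta_A\zeta_B$ and changes the sign $(-1)^{|B|}$. By the switching lemma these pairs cancel.

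The remaining pairs contribute $\sum_{U\cap S=\emptyset}\alpha(U)Z^A_{G\setminus U}Z^B_{G\setminus U}$. Since $G\setminus U$ has no ghost, this vanishes unless $|B|$ is even. Hence
\[
\pi_S(\zeta)\pi_S(-\zeta)=\mathbf E\big[\one_{\{S\nc\g\}}\,\pi_S^{\cC}(\zeta)^2\big],
\]
where $\pi_S^\cC$ is the law of the spins in $S$ for the zero-field model on $G\setminus\cC$. As $\sum_\zeta\pi^\cC_S(\zeta)=1$, the triangle inequality in $L^2(\mathbf P)$ finishes the proof.
\end{proof}

\subsubsection{Proof of Theorem~\ref{C}}
Let $S\subset V$ be connected and contain $x$ and $y$. By the max-flow min-cut theorem there is a flow of value $\Phi(S)$ from $S$ to $\g$ which respects the capacities. We may take it to be a sum of flows along paths which meet $S$ only at their starting points. Let $a_z$ be the amount which starts at $z$. Then $a$ is supported on $S$ and $|a|=\Phi(S)$. Also $a(U)\le\Phi(U)$ for all $U\subset V$, because the flow starting in $U$ crosses every cut separating $U$ from $\g$.

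Let $X$ and $s$ be as in Lemma~\ref{ld}. Since $X$ is an odd function of the spins in $S$,
\[
\mathcal B(S)\le\sum_\zeta\tfrac12\big(\pi_S(\zeta)e^{-sX(\zeta)}+\pi_S(-\zeta)e^{sX(\zeta)}\big)=\la e^{-sX}\ra\le e^{-\frac3{16}\kappa m^2\Phi(S)} .
\]
Lemma~\ref{currents} now gives the theorem. \qed

\section{The magnetization of the quantum model}\label{S4}

\subsubsection{The space-time ferromagnet}
We allow site-dependent fields $\mathbf h=(h_i)$. Let $\beta<\infty$ and $\eps=\beta/n$. By the Lie--Trotter formula, $\sz$-correlations are the limits as $n\to\infty$ of the correlations of a ferromagnet on $V=\T_N\times(\eps\Z/\beta\Z)$. Its horizontal couplings are $\eps\rho J_{ij}$ and its ghost couplings are $\eps h_i$. Its vertical edges, which join consecutive times, have $w_e=2/(e^{\eps\lambda}-1)$. We call this the \emph{Trotter model}. The inequalities of Section~\ref{S2} pass through it to the quantum model, including $\beta=\infty$.

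\begin{lemma}\label{basic}
Suppose that all $h_i>0$, and let $0<\delta\le1$. Let $m$ be the minimum over $i$ of $\la\sz_i\ra$ at the parameters $(e^{-\delta}\mathbf h,e^{-\delta}\rho,e^\delta\lambda)$. Put $\gamma=\min\{1,\sum_ih_i\}$ if $\beta=\infty$, and $\gamma=\min\{1,N\min_ih_i\}$ if $\beta<\infty$. Then, at the parameters $(\mathbf h,\rho,\lambda)$,
\[
\la\sz_\su;\sz_\sv\ra\le\exp\big(-c\,\delta^2m^4\gamma\,\dd(\su,\sv)\big).
\]
\end{lemma}

\begin{proof}
We apply Theorem~\ref{C} to the Trotter model. For the ground state we do so at a finite $\beta\ge1/\min_ih_i$ and let $\beta\to\infty$ at the end. By convexity of the exponential, the couplings $\sJ(\delta)$ are at least those of the Trotter model with parameters $(e^{-\delta}\mathbf h,e^{-\delta}\rho,e^\delta\lambda)$. So it suffices to prove $\Phi(\su,\sv)\ge c\gamma\,\dd(\su,\sv)$ for small $\eps$. The horizontal, ghost and vertical capacities are then at least $\eps\rho J_{ij}$, $\eps h_i$ and $1/2$ respectively.

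Let $S$ be connected and contain $\su=(i,s)$ and $\sv=(j,t)$, and let $S\subset U\subset V$. The set $S$ meets at least $|s-t|/\eps$ time slices. In each of them, $\partial U$ contains a horizontal edge or all the ghost edges. So $\partial U$ has capacity at least $c\gamma|s-t|$.

For the spatial distance, take the ground state first. The set $S$ meets at least $c|i-j|$ time circles. On each, $\partial U$ contains a vertical edge or all the ghost edges. The latter have total capacity at least $\beta\min_ih_i\ge1$, so $\partial U$ has capacity at least $c|i-j|$.

Now let $\beta<\infty$, so that $d\ge2$. Fix linearly independent $k_1,k_2$ in the support of $J$. Fix also $d$ linearly independent integer linear forms, each of which vanishes at $k_1$ or at $k_2$. Lift a path in $S$ from $\su$ to $\sv$ to $\Z^d$. Along it one of these forms changes by at least $c|i-j|$, in bounded steps. Since $|i-j|\le CN$, this form takes at least $c|i-j|$ values modulo $N$.

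Hence, for $k=k_1$ or $k=k_2$, the set $S$ meets at least $c|i-j|$ of the disjoint sheets $(i'+\Z k)\times(\eps\Z/\beta\Z)$. Each sheet consists of at least $cN$ time circles. In a sheet met by $S$, the set $\partial U$ contains a vertical edge, or all the edges between two neighbouring circles, or all the ghost edges. In each case the capacity is at least $c\gamma$.
\end{proof}

Let $M_{N,t}(h)$ be $\la\sz_0\ra$ on $\T_N$ at the parameters $(h,e^{-t}\rho,e^t\lambda)$, where $|t|\le2$. It is non-increasing in $t$, and non-decreasing and concave in $h\ge0$. Comparison with $\rho=0$ gives $M_{N,t}(h)\ge ch$ for $h\le1$. By concavity, $M_{N,t}(e^{-\delta}h)\ge M_{N,t}(h)/3$ for $\delta\le1$. So Lemma~\ref{basic} shows that at these parameters, for $|t|\le1$,
\begin{equation}\label{rate}
\la\sz_\su;\sz_\sv\ra\le e^{-\mu\dd(\su,\sv)},\qquad \mu=c\,\delta^2M_{N,t+\delta}(h)^4\min\{1,h/h_*\}.
\end{equation}
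Summing over $\sv$ gives $\partial_hM_{N,t}(h)\le C\mu^{-(d+1)}$. Taking $\delta=1$ shows that
\begin{equation}\label{crude}
\la\sz_\su;\sz_\sv\ra\le e^{-ch^4\dd(\su,\sv)}\qquad\text{for }h_*\le h\le1 .
\end{equation}

\subsubsection{Changing the volume and the field}
From now on all values of $t$ and $t+\delta$ lie in $[-1,1]$, and $0<\delta\le1$.

\begin{lemma}\label{volume}
For $0<h\le1$ the limit $M_t(h)=\lim_NM_{N,t}(h)$ exists. If $N\ge1/h$, then
\[
|M_{N,t}(h)-M_t(h)|\le Ch^{-4}N^de^{-ch^4N}.
\]
\end{lemma}

\begin{proof}
We may assume that $N\ge8R$. Let $\Lambda$ be the cube of side about $N/2$ centred at $0$, and let $M^+$ be the magnetization at $0$ in $\Lambda$ with plus boundary conditions. Let $N'\ge N$. By Griffiths, $M_{N',t}(h)\le M^+$.

Now add, on $\T_{N'}$, the field $2e^{-t}\rho\sum_jJ_{0j}$ at the sites of $\Lambda$ which interact with $\Lambda^c$. Whatever the spins outside $\Lambda$, the total field on $\Lambda$ is then at least the one produced by plus boundary conditions. By FKG, the new magnetization at $0$ is at least $M^+$. By GHS and \eqref{crude}, it exceeds $M_{N',t}(h)$ by at most $Ch^{-4}N^de^{-ch^4N}$. So all the $M_{N',t}(h)$ with $N'\ge N$ lie within this distance of $M^+$.
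\end{proof}

The next lemma is a finite-size criterion. If there is magnetization at a polynomially small field, then it persists down to much smaller fields once the couplings are increased slightly. Put $\alpha=1/(10(d+1))$.

\begin{lemma}\label{boot}
There is $c_0>0$ such that, if $h_*\le h_0\le c_0(\delta^2m^5)^{2(d+1)}$ and $M_{N,t+\delta}(h_0)\ge m$, then $M_{N,t}(h_*^{1+\alpha})\ge m/2$.
\end{lemma}

\begin{proof}
Suppose that $h_*\le h\le1$ and $M_{N,t+\delta}(h)\ge m$. For $h^{1+\alpha}\le h'\le h$, concavity gives $M_{N,t+\delta}(h')\ge h^\alpha m$, and also $h'/h_*\ge h^\alpha$. So \eqref{rate} holds at the field $h'$ with $\mu\ge c\delta^2m^4h^{5\alpha}$. Integrating the bound on $\partial_hM_{N,t}$ over this interval, we get
\begin{equation}\label{step}
M_{N,t}(h^{1+\alpha})\ge m-C(\delta^2m^4)^{-(d+1)}h^{1/2}.
\end{equation}

Let $h_{k+1}=\max\{h_k^{1+\alpha},h_*\}$, and let $n$ be the first index with $h_n=h_*$. Apply \eqref{step} at $h_0,\dots,h_n$ in turn, using $2^{-k-1}\delta$ in place of $\delta$ at step $k$. The parameter $t+\delta$ is thereby lowered by less than $\delta$ in all. For $1\le k\le n$ we have $h_k\le h_0^{(1+\alpha)^{k-1}}$. As long as the magnetization stays above $m/2$, the total loss is therefore at most
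\[
C(\delta^2m^4)^{-(d+1)}\sum_{k=0}^n4^{k(d+1)}h_k^{1/2}\le C'(\delta^2m^4)^{-(d+1)}h_0^{1/2}.
\]
This is at most $m/2$ if $c_0$ is small.
\end{proof}

\subsubsection{The differential inequality}
Theorem~B of \cite{CI} (see also \cite{BG}) states that, for all $N$ and $\beta<\infty$, the magnetization satisfies
\[
M\le h\,\partial_hM+M^3+M^2\rho\,\partial_\rho M-2\lambda M^2\partial_\lambda M .
\]
As $\partial_\rho M\ge0$, the function $M=M_{N,t}(h)$ satisfies $M\le h\partial_hM+M^3-2M^2\partial_tM$. Following \cite{ABF}, divide by $hM$ and integrate over $[t,t+\delta]\times[h_1,h_2]$, where $0<h_1<h_2\le1$. Using monotonicity in $t$ and $M\le1$, and then passing to the limit, we obtain
\begin{equation}\label{abf}
\log\frac{M_{t+\delta}(h_1)}{h_1}\le\log\frac1{h_2}+\frac2\delta\int_{h_1}^{h_2}M_t(h)^2\,\frac{\dd h}h .
\end{equation}

\section{Proof of Theorem A: Exponential decay}\label{S5}

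Let $N_0=C_0\Delta^{-37(d+1)}$, where $C_0$ is a large constant, and let $\nu=148d(d+1)$. If $N<N_0$, then $h\ge h_*\ge N_0^{-d}$, and \eqref{crude} gives the first bound of \eqref{decay}. So, for that bound, we assume $N\ge N_0$.

\subsubsection{$\mathsf z$-correlations in the ordered phase}
Apply \eqref{abf} with $t=\Delta/2$ and $\delta=\Delta/4$. Here $M_{t+\delta}(0+)>0$. Dividing by $\log(1/h_1)$ and letting $h_1\downarrow0$, we find $M_{\Delta/2}(0+)^2\ge\Delta/8$.

Put $m=\sqrt\Delta/4$ and $h_0=c_0(\delta^2m^5)^{2(d+1)}=c\Delta^{9(d+1)}$. Then $h_0\ge h_*$ and $h_0^4N\ge cC_0/\Delta$. If $C_0$ is large, Lemma~\ref{volume} gives $M_{N,\Delta/2}(h_0)\ge m$. By Lemma~\ref{boot},
\begin{equation}\label{mag}
M_{N,\Delta/4}(h_*^{1+\alpha})\ge\sqrt\Delta/8 .
\end{equation}
Now \eqref{rate}, with $t=0$ and $\delta=\Delta/4$, gives the rate $\mu=c\Delta^4$ for all $h\ge h_*$. \qed

\subsubsection{$\mathsf z$-correlations in the disordered phase}
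Here $M_{-3\Delta/4}(0+)=0$. Apply Lemma~\ref{boot} with $t=-3\Delta/4$ and $\delta=\Delta/4$, and let $N\to\infty$. It shows that $M_{-\Delta/2}(h)>m$ is impossible when $h\le c_0(\delta^2m^5)^{2(d+1)}$. In other words,
\[
M_{-\Delta/2}(h)\le C\Delta^{-2/5}h^\alpha\qquad(0<h\le1).
\]
Use \eqref{abf} with $t=-\Delta/2$, $\delta=\Delta/2$ and $h_2=\Delta^{9(d+1)}$. The integral is at most $C\Delta^{-4/5}h_2^{2\alpha}=C\Delta$. Hence $M_0(h)\le\chi h$ for small $h$, where $\chi=C\Delta^{-9(d+1)}$.

Consider $\Lambda=\{-L,\dots,L\}^d$ with free boundary conditions. Its magnetization at the origin is at most $M_0(h)$. Dividing by $h$ and letting $h\downarrow0$, we find that at zero field
\[
\sum_{j\in\Lambda}\int\la\sz_{(0,0)}\sz_{(j,s)}\ra_\Lambda\,\dd s\le\chi .
\]
Thus $\eps\sum_x\la\sigma_o\sigma_x\ra_\Lambda\le2\chi$ in the Trotter model, where $o=(0,0)$. This holds for small $\eps$ and, in the ground state case, for large finite $\beta$.

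For $0\le r\le L$, let $S_r=\{(j,s):|j|_\infty\le r,\ |s|\le r\}$. A vertical edge lies in $\partial S_r$ for a set of $r$ of measure at most $\eps$. A horizontal edge does so for a set of measure at most $R$, and it has $\tanh\sJ_e\le C\eps$. By Griffiths, therefore, $\int_0^L\varphi(S_r)\,\dd r\le C\chi$. With $L=\lceil2C\chi\rceil$ we obtain an $r$ such that $\varphi(S_r)\le1/2$.

For large $C_0$ we have $N\ge4(L+R)$. Iterating \eqref{sl} on the torus then gives
\begin{equation}\label{sub}
\la\sz_\su\sz_\sv\ra\le2\exp\big(-c\Delta^{9(d+1)}\dd(\su,\sv)\big)\qquad\text{at }h=0 .
\end{equation}
By GHS the same bound holds for $\la\sz_\su;\sz_\sv\ra$ at every $h\ge0$. \qed

\subsubsection{$\mathsf x$- and $\mathsf{xz}$-correlations}
These correlations are bounded by $2$, so we may assume that $\dd(\su,\sv)\ge C$. Insert $\Sx$ at $\su=(i,s)$ in the Trotter product. Sum over the spins of the $i$-th circle inside the window of length $1/(2K)$ centred at $s$, keeping all other spins fixed. The insertion is then replaced by the function
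\[
f_\su=\frac{\la\zeta'|W_+\Sx W_-|\zeta\ra}{\la\zeta'|W_+W_-|\zeta\ra}.
\]
Here $\zeta,\zeta'$ are the spins at the ends of the window. The matrices $W_\pm$ are products of factors $e^{\eps\lambda\Sx}e^{\eps b\sz}$, one for each time step, where $|b|\le C$ is the field due to $h$ and to the neighbouring spins.

All these matrices have non-negative entries, and the denominator is at least $c$. The numerator and the denominator are at most $C$, and each changes by at most $C\eps$ when one neighbouring spin is flipped. Hence $f_\su$ depends only on spins within a bounded distance of $\su$, and $\sum_x\operatorname{osc}_xf_\su\le C$.

For distant $\su$ and $\sv$ the two windows do not interact. So $\la\Sx_\su;\Sx_\sv\ra$ and $\la\sz_\su;\Sx_\sv\ra$ are the limits of $\la f_\su;f_\sv\ra$ and $\la\sigma_\su;f_\sv\ra$. By \eqref{new}, the second bound of \eqref{decay} follows from the first. \qed

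\section{Proof of Theorem B: The ground state $\beta=\infty$}\label{S6}

\subsubsection{Decay in time gives a gap}
Let $H$ be a finite volume Hamiltonian of the form \eqref{ham} with non-negative, possibly site-dependent, fields. By the Perron--Frobenius theorem its ground state $\psi$ is unique and strictly positive in the $\mathsf z$-basis. An eigenvector of the second eigenvalue can thus be written as $f\psi$, with $f$ a real function of the spins. The truncated correlation of $f$ at time distance $t$ is a positive multiple of $e^{-t\operatorname{gap}(H)}$. By \eqref{new},
\begin{equation}\label{gap}
\la\sz_{(i,t)};\sz_{(j,0)}\ra\le Ce^{-\mu t}\ \text{ for all }i,j\text{ and }t\ge0\quad\Longrightarrow\quad\operatorname{gap}(H)\ge\mu .
\end{equation}

The Trotter model of $\cH^+_\Lambda$ is obtained from that of a large torus by sending the fields outside $\Lambda$ to $+\infty$. By GHS, the first bound of \eqref{decay} holds for $\cH_\Lambda^+$ at every $h>0$. By continuity it holds at $h=0$. This proves part (1). The disordered case of part (2) follows from \eqref{sub} and \eqref{gap}.

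\subsubsection{States of low energy}
Fix $(\rho,\lambda)$ in the ordered phase. From here on the constants $C$, but not $c$, may depend on this point. Let $H$ be $\cH_N$ at $h=0$, and let $H_*=H-h_*\sum_i\sz_i$, so that $\|H_*-H\|\le1$. Let $\la\cdot\ra$ be the ground state of $H_*$, and put $m=\la\sz_0\ra$. By \eqref{mag}, $m\ge\sqrt\Delta/8$ for large $N$.

\begin{lemma}\label{low}
Let $A\subset\Z^d$ have finite even cardinality, and let $W=\sum_{x\in\T_N}\sz_{A+x}$. If $\omega_N$ are states with $\omega_N(H)\le E_0+1$, then $N^{-d}\omega_N(W)-\la\sz_A\ra\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $-N^d\mathsf e(\rho',s)$ be the lowest eigenvalue of $H_*-sW$ with $\rho$ replaced by $\rho'$. The function $\mathsf e$ is convex in $\rho'$ and $1$-Lipschitz in $s$. Its second derivative in $\rho'$ is an integrated truncated correlation of the interaction terms. By Theorem~\ref{A} and \eqref{new}, $\partial_{\rho'}^2\mathsf e(\rho',0)\le C$ for $\rho'$ near $\rho$. For small $s>0$ and $\theta=\sqrt s$, it follows that
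\[
\partial_\rho\mathsf e(\rho,s)-\partial_\rho\mathsf e(\rho,-s)\le\frac{\mathsf e(\rho+\theta,0)+\mathsf e(\rho-\theta,0)-2\mathsf e(\rho,0)+4s}\theta\le C\sqrt s .
\]
Let $\la\cdot\ra_\pm$ be the ground state of $H_*\mp sW$. The left side above equals
\[
\tfrac12\sum_jJ_{0j}\big(\la\sz_0\sz_j\ra_+-\la\sz_0\sz_j\ra_-\big).
\]
By \eqref{gin} every term is non-negative, so every term is at most $C\sqrt s$.

Put $r(B)=\la\sz_B\ra_-/\la\sz_B\ra_+$. By Griffiths, $\la\sz_B\ra_+\ge m^{|B|}$. If $J_{ij}>0$, then \eqref{gin}, applied to $B$ and $B\triangle\{i,j\}$, gives
\[
|r(B)-r(B\triangle\{i,j\})|\le Cm^{-2|B|-2}\sqrt s .
\]
The set $A$ is a symmetric difference of finitely many such pairs, and $r(\emptyset)=1$. Hence $\la\sz_A\ra_+-\la\sz_A\ra_-\le C_A\sqrt s$.

Let $\omega$ be either $\omega_N$ or $\la\cdot\ra$. Then $\omega(H_*)$ exceeds the lowest eigenvalue of $H_*$ by at most $3$. The variational principle for $H_*\mp sW$ gives
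\[
\la W\ra_--3/s\le\omega(W)\le\la W\ra_++3/s .
\]
So $|N^{-d}\omega_N(W)-\la\sz_A\ra|\le C_A\sqrt s+6/(sN^d)$, and we take $s=N^{-1/2}$.
\end{proof}

Let $U$ be a cube and let $Q=|U|^{-1}\sum_{i\in U}\sz_i$. Below, $o(1)$ denotes a quantity which tends to zero when first $N\to\infty$ and then $|U|\to\infty$. For $k\in\{0,2\}$, let $\mathcal V_k$ be the span of the lowest $k+1$ eigenvectors of $H$. For $k=2$ we only need to consider those $N$ for which $E_2-E_0\le1$.

The operator $(Q^2-m^2)^2$ is an even polynomial in the spins. By Theorem~\ref{A},
\[
\la(Q^2-m^2)^2\ra\le4\la Q;Q\ra\le C/|U| .
\]
Apply Lemma~\ref{low} to the normalized trace on $\mathcal V_k$. It shows that for some translate of $U$, which we now fix,
\begin{equation}\label{conc}
\|(|Q|-m)\psi\|\le o(1)\|\psi\|\qquad\text{for all }\psi\in\mathcal V_k .
\end{equation}

\subsubsection{The two lowest levels}
Choose non-negative $C$-Lipschitz functions $f_\pm$ with $f_+^2+f_-^2=1$, $f_-(q)=f_+(-q)$, and $f_+(q)=0$ for $q\le-m/2$. We write $f_\pm$ also for the operators $f_\pm(Q)$.

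The matrix $f_+Hf_++f_-Hf_--H$ only connects configurations $\sigma,\sigma'$ which differ at one site of $U$. Its entries are $\frac\lambda4\sum_\pm(f_\pm(\sigma)-f_\pm(\sigma'))^2\le C|U|^{-2}$, so its norm is at most $C/|U|$. Also $|Q\mp m|\le3\big||Q|-m\big|$ on the support of $f_\pm$. Hence, for $\psi\in\mathcal V_k$,
\begin{equation}\label{ims}
\begin{gathered}
\sum_\pm\big(f_\pm\psi,(H-E_0)f_\pm\psi\big)\le(E_k-E_0+o(1))\|\psi\|^2,\\
\|(Q\mp m)f_\pm\psi\|\le o(1)\|\psi\| .
\end{gathered}
\end{equation}
Both terms of the sum are non-negative.

Let $k=0$ and let $\psi$ be the normalized ground state of $H$. It is even under the global spin flip. The vector $(f_+-f_-)\psi$ is odd, hence orthogonal to $\psi$. Its norm is $1-o(1)$ by \eqref{conc}, since $f_+f_-=0$ where $|Q|\ge m/2$. By \eqref{ims}, its energy above $E_0$ is $o(1)$. Thus $E_1-E_0\to0$.

\subsubsection{The third level}
Let $k=2$. The quadratic forms $\|f_\pm\psi\|^2$ add up to $\|\psi\|^2$ on the three-dimensional space $\mathcal V_2$. So one of them is at least $\|\psi\|^2/2$ on a two-dimensional subspace. Apply the corresponding $f_\pm$ to this subspace, followed by the global spin flip if the sign is minus. By \eqref{ims}, we obtain a two-dimensional space of vectors $\xi$ with
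\[
(\xi,(H-E_0)\xi)\le\big(2(E_2-E_0)+o(1)\big)\|\xi\|^2,\qquad\|(Q-m)\xi\|\le o(1)\|\xi\| .
\]

Consider now
\[
H^\circ=H-Q-h_*^{1+\alpha}\sum_i\sz_i .
\]
The last term has norm $N^{-d\alpha}=o(1)$. By the min-max principle, the second eigenvalue of $H^\circ$ is at most $E_0+2(E_2-E_0)-m+o(1)$.

In the ground state of $H^\circ$, the mean of $Q$ is at most $M_{N,0}(h_*+1/|U|)$ by Griffiths. By concavity and Theorem~\ref{A}, this is at most $m+C/|U|$. So the lowest eigenvalue of $H^\circ$ is at least $E_0-m-o(1)$, and
\[
\operatorname{gap}(H^\circ)\le2(E_2-E_0)+o(1).
\]

On the other hand, the fields in $H^\circ$ sum to at least $1$, and each is at least $h_*^{1+\alpha}$. By \eqref{mag} and concavity, Lemma~\ref{basic} applies to $H^\circ$ with $\gamma=1$, $\delta=\Delta/4$ and minimal magnetization at least $\sqrt\Delta/24$. By \eqref{gap}, $\operatorname{gap}(H^\circ)\ge c\Delta^4$. Therefore $\liminf_N(E_2-E_0)\ge c\Delta^4/2$, which completes the proof of Theorem~\ref{B}. \qed

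\end{document}
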